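# Can Single-Qubit Measurements Estimate the Fidelity of a Generic Quantum State?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fidelity to a known target is the standard measure of how well a device prepares an $n$-qubit state, and single-qubit measurements are the easiest to trust. For generic targets, however, existing single-qubit methods either use exponentially many copies or determine the infidelity only up to a fixed or growing factor. We introduce **TRESS** (*Tapered REsidualized Single-qubit Shadows*), an estimator that measures each qubit in a random Pauli basis and combines the target's centered predictions for outcomes near the observed one. For all but an exponentially small fraction of targets, and for every laboratory state, TRESS attains additive error $\varepsilon$ from $n^{\log_3(1/\varepsilon)+O(1)}$ copies. We prove a matching lower bound for all separable measurements, including adaptive ones tailored to the target. For each sufficiently small fixed $\varepsilon$, the copy complexity is $n^{\kappa+O(1)}$, where $\kappa=\log_3(1/\varepsilon)-\frac12\log_3\log(1/\varepsilon)$. The cost is therefore polynomial at every constant accuracy, and $n^{\Theta(\log n)}$ at inverse-polynomial accuracy. Both bounds also hold for targets prepared by random circuits of sufficiently large polynomial size.

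## 1 Introduction

An experimenter who intends to prepare a pure state $\psi$ on $n$ qubits obtains some mixed state $\rho$ instead. The quality of the preparation is summarized by the fidelity $F=\langle\psi|\rho|\psi\rangle$. With entangling measurements, $O(\varepsilon^{-2})$ copies determine $F$ to within $\varepsilon$ [14]. Such measurements, however, rely on the same multi-qubit gates whose quality is in question. It is preferable to measure one qubit at a time. The difficulty is that a generic target is almost maximally entangled, so that every small group of its qubits looks like pure noise.

In this paper, we determine how many copies single-qubit measurements need in order to estimate $F$ for a generic target, with no assumption on $\rho$. To our knowledge, no subexponential bound was previously available for arbitrarily small constant $\varepsilon$. We show that polynomially many copies suffice, and we identify the degree of the polynomial up to an additive absolute constant. The estimator, **T**apered **RE**sidualized **S**ingle-qubit **S**hadows (TRESS), and its analysis have three components.

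*Residualized Predictions over Small Flip Sets.* The target predicts a probability for every measurement outcome. We subtract the value that pure noise would give, and aggregate these residuals over all outcomes that differ from the observed one on at most $k$ qubits. For fixed $k$, the resulting score has polynomial size.

*Tapered Calibration Weights.* Discarding distant outcomes creates bias. We reduce it by giving each flip distance its own weight. Explicit weights bring the bias down to order $3^{-k}/\sqrt k$ times the infidelity.

*A Bias Bound for Every Laboratory State.* The state $\rho$ may depend on the target in any way, so an analysis under a noise model would not suffice. We control the bias in operator norm. A matrix concentration argument shows that the mean score depends on $\rho$ only through its overlaps with low-weight Pauli corruptions of $\psi$, up to an exponentially small error.

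The rational function that generates the weights also yields the lower bound. It produces two states whose fidelities differ by order $3^{-k}/\sqrt k$, yet no separable measurement distinguishes them with fewer than order $\binom nk/(n\log n)$ copies. Adaptivity and knowledge of the target thus improve the exponent by at most an additive constant.

Several lines of earlier work are relevant. Direct fidelity estimation [6, 9] and local classical shadows [8, 14] are unbiased and use only single-qubit measurements, but their cost is exponential for generic targets. Linear cross-entropy benchmarking [1] uses few copies, but it tracks the fidelity only under assumptions on the noise. TRESS interpolates between cross-entropy benchmarking in random bases and local shadows.

The closest results concern certification, which asks to distinguish infidelity at most $\Delta$ from infidelity at least $K\Delta$. Huang, Preskill and Soleimanifar [15] achieved $K=O(n^2)$ for almost all targets. Gupta, He and O'Donnell [12] achieved $K=O(n)$ for all targets using adaptivity. For almost all targets, Coladangelo, Li, Slote and Wu [5] reduced the ratio to $O(\log n)$, and Coladangelo, Li and Slote [4] reduced it to a constant, with a number of copies independent of $n$. Our estimator reaches every ratio $K>1$. Our lower bound shows that the number of copies must grow with $n$ once $K$ is close enough to one.

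We also draw on known techniques. Flammia and O'Donnell [10] connected Pauli errors under random product measurements to population recovery, where the weights $(-1/2)^j$ arise. Complex-analytic extremal problems were used for population recovery in [7, 16]. The coefficient estimate in Lemma 2 is due to Szehr and Zarouf [18]; we include a short proof. Lemma 3 follows the iterated noncommutative Khintchine method of [2, 13], and nets of product vectors were applied to random states in [11].

Section 2 describes the setting and the estimator, and Section 3 gives further uses of it. Section 4 states the assumptions and theorems. All proofs are in the Supplementary Materials.

## 2 Setup and Methodology

Let $N=2^n$, $\Psi=|\psi\rangle\langle\psi|$ and $\Psi^\circ=\Psi-I/N$. The letter $P$ denotes a Pauli string in $\{I,X,Y,Z\}^{\otimes n}$, and its weight $|P|$ is the number of non-identity factors. The analyst knows $\psi$ and receives $T$ copies of an unknown $\rho$.

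For a product unit vector $\phi=\phi_1\otimes\cdots\otimes\phi_n$ and a set $A\subseteq\{1,\dots,n\}$, let $\phi^A$ be obtained by replacing $\phi_i$ with an orthogonal unit vector for each $i\in A$. The vectors $\phi^A$ form an orthonormal basis. The residualized prediction at $\phi$ is
$$r(\phi)=N|\langle\phi|\psi\rangle|^2-1=N\langle\phi|\Psi^\circ|\phi\rangle .$$

### 2.1 Motivation and the Source of Bias

Suppose each qubit is measured in a uniformly random Pauli basis, and let $\phi$ be the product of the observed eigenvectors. Given weights $\omega_0,\dots,\omega_k$, consider the score
$$S(\phi)=\sum_{|A|\le k}\omega_{|A|}\,r(\phi^A).\tag{1}$$

The following heuristic explains how to choose the weights. Let $\rho=P\Psi P$ with $|P|=w$. Each of the $w$ errors is invisible when it commutes with the measured basis, and otherwise flips one outcome. The number of flips therefore equals $j$ with probability
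$$\beta(w,j)=\binom wj\Big(\frac23\Big)^j\Big(\frac13\Big)^{w-j}.$$
For a generic target, $r(\phi^A)$ should have mean close to one when $A$ undoes the flips, and close to zero otherwise. The mean score should then be close to
$$\lambda_w=\sum_{j\le k}\beta(w,j)\,\omega_j .\tag{2}$$
The fidelity is one for $w=0$ and nearly zero for $w\ge1$. We therefore want $\lambda_w/\lambda_0$ to be small for all $w\ge1$. Theorem 1 makes this reasoning rigorous for arbitrary $\rho$.

With $k=0$, we have $\lambda_w/\lambda_0=3^{-w}$, so a single-qubit error is credited with one third of a perfect preparation. With $k=n$ and $\omega_j=(-1/2)^j$, the quantity $S+1/N$ is the local shadow estimator, which is unbiased but has exponential variance. Much of the bias already disappears at $k=1$. The score
$$r(\phi)-\frac25\sum_{i=1}^n r(\phi^{\{i\}})$$
has $\lambda_w=3^{-w}(1-4w/5)$, and hence $|\lambda_w|\le1/15$ for every $w\ge1$.

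### 2.2 TRESS: Implementation Details

Fix a radius $k\ge1$.

**Step 1 (Random Pauli measurements).** Measure every qubit of every copy in a basis drawn independently and uniformly from $\{X,Y,Z\}$. Record the observed product vectors $\phi_{(1)},\dots,\phi_{(T)}$.

This step uses neither the target nor the radius.

**Step 2 (Residualized predictions).** For each copy $i$, compute $r(\phi_{(i)}^A)$ for all $|A|\le k$.

This requires $\sum_{j\le k}\binom nj$ amplitudes of $\psi$ in the measured basis. As in cross-entropy benchmarking, the amplitudes may be expensive to compute. Our guarantees concern the number of copies.

**Step 3 (Tapered calibration weights).** With $\theta_{m,j}=\mathbb P[\mathrm{Binomial}(m,8/9)>j]$, set
$$\omega_j=\Big(-\frac12\Big)^j\Big(\frac98\,\theta_{k+1,j}-\frac18\,\theta_{k-1,j}\Big),\qquad j=0,\dots,k.\tag{3}$$

For $k=1$, these weights are proportional to those in the example above. Their relative bias is
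$$b_k=\sup_{w\ge1}|\lambda_w|/\omega_0 .$$

**Step 4 (Estimation).** Report
$$\widehat F=\frac1{T\omega_0}\sum_{i=1}^T S(\phi_{(i)}).$$

## 3 Extensions

The statements in this section follow from the theorems of Section 4, and hold for the targets covered there.

### 3.1 Certification with Any Tolerance Ratio

Let $\eta,\Delta\in(0,1]$ with $\eta\Delta\ge2^{-n/200}$. Apply Theorem 2 with $k=\lceil\log_3(8/\eta)\rceil$ and $\alpha=\eta\Delta/8$. On its success event,
$$1-F\le\Delta\ \Longrightarrow\ 1-\widehat F\le(1+\eta/4)\Delta,$$
$$1-F\ge(1+\eta)\Delta\ \Longrightarrow\ 1-\widehat F\ge(1+5\eta/8)\Delta .$$
The tolerance ratio $1+\eta$ is therefore achieved with $O(n^{k+1}\Delta^{-2})$ copies.

### 3.2 Cross-Entropy Benchmarking in Random Bases

Taking $k=0$ and $\omega_0=1$ in Theorem 1 gives, for every $\rho$,
$$F-2^{-n/100}\ \le\ \mathbb E_\rho[r(\phi)]\ \le\ F+\frac{1-F}3+2^{1-n/100}.$$
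Thus a final layer of random single-qubit basis changes makes the linear cross-entropy score a valid measure of infidelity, within a factor $3/2$, under arbitrary preparation noise.

### 3.3 Many Targets and Drifting Sources

The same data can be reused for $J$ targets, with $\delta$ replaced by $\delta/J$ in Theorem 2. The state of each copy may also depend on earlier bases and outcomes. Replacing Hoeffding's inequality with Azuma's in the proof then gives the same guarantee for the average fidelity of the $T$ states.

## 4 Theoretical Investigations

Throughout, $n$ exceeds an absolute constant, and $C,c>0$ denote absolute constants that may change between occurrences. We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$ for the operator, Frobenius and trace norms. The first assumption specifies what a generic target is.

**Assumption 1 (Generic target).** *With $q_0=2n^2$, the random target satisfies*
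$$\big\|\mathbb E[\Psi^{\otimes q_0}]-\mathbb E_{\rm Haar}[\Psi^{\otimes q_0}]\big\|_1\le N^{-4q_0}.$$

Haar-random states satisfy this trivially. Random nearest-neighbor circuits with $\mathrm{poly}(n,q,\log(1/\eta))$ gates form $\eta$-approximate unitary $q$-designs [3]. The assumption therefore also covers the outputs of random circuits of sufficiently large polynomial size.

Our first result justifies the heuristic of Section 2.1. Define
$$\pi_w(\rho)=\sum_{|P|=w}\langle\psi|P\rho P|\psi\rangle\ \ge0,$$
so that $\pi_0(\rho)=F$.

**Theorem 1 (Mean and range of the score).** *Let Assumption 1 hold. Fix $0\le k\le n/200$ and real weights with $|\omega_j|\le2^{1-j}$. With probability at least $1-2^{-n}$ over $\psi$, the following hold.*

*(i) For every state $\rho$,*
$$\Big|\mathbb E_\rho[S]-\sum_{w\le n/50}\lambda_w\pi_w(\rho)\Big|\le2^{-n/100},\qquad\sum_{w\le n/50}\pi_w(\rho)\le1+2^{-n/100}.$$

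*(ii) If $k\ge1$, then $S(\phi)^2\le Cn4^{-k}\binom nk$ for every possible outcome $\phi$ of Step 1.*

As far as the mean score is concerned, every laboratory state behaves like a mixture of low-weight Pauli corruptions of the target and pure noise. Combining this with the weights (3) gives the upper bound.

**Theorem 2 (Accuracy of TRESS).** *Let Assumption 1 hold and $1\le k\le n/200$. Then $b_k\le3^{-k}\min\{1,C/\sqrt k\}$. Moreover, with probability at least $1-2^{-n}$ over $\psi$, the following holds for all $\rho$, all $\alpha\ge2^{2-n/100}$ and all $\delta\in(0,1)$. If*
$$T\ge Cn\,4^{-k}\binom nk\frac{\log(2/\delta)}{\alpha^2},$$
*then*
$$\mathbb P_\rho\big[\,|\widehat F-F|\le b_k(1-F)+\alpha\,\big]\ge1-\delta .$$

In particular, let $2^{-n/200}\le\varepsilon<1$, and take $k=\lceil\log_3(2/\varepsilon)\rceil$ and $\alpha=3^{-k}$. Then $O(n^{k+1}\log(2/\delta))$ copies give additive error $\varepsilon$.

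The lower bound applies to a much larger class of procedures.

**Assumption 2 (Separable procedure).** *The procedure applies to $\rho^{\otimes T}$ a POVM of the form $|\Phi_o\rangle\langle\Phi_o|\,m(do)$, where $m$ is a finite measure and each $\Phi_o$ is a product of $nT$ single-qubit unit vectors. It then processes the outcome $o$ classically. Both stages may depend on $\psi$.*

This covers every protocol made of single-qubit measurements, even when they are generalized, adaptive, repeated, or interleaved across copies. Indeed, the effect associated with any transcript is a tensor product of positive single-qubit operators, and diagonalizing them only refines the outcome.

**Theorem 3 (Lower bound).** *Let Assumption 1 hold and $1\le k\le n/200$. With probability at least $1-2^{-n}$ over $\psi$, the following holds for every $F_0\in[0,1)$. Suppose a procedure satisfying Assumption 2 estimates $F$ to within*
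$$(1-F_0)\,\frac{3^{-k}}{20\sqrt k}$$
*with probability at least $2/3$, for every $\rho$ with $F\ge F_0$. Then*
$$T\ge\frac{c}{n\log n}\binom nk .$$

The parameter $F_0$ shows that the difficulty persists for high-quality preparations. In both theorems, the exponent is governed by the accuracy relative to the infidelity.

Let $T^*(\psi,\varepsilon)$ be the least number of copies with which a separable procedure attains error at most $\varepsilon$, with probability at least $2/3$, for every $\rho$.

**Corollary 1 (Copy complexity).** *There is an absolute constant $\varepsilon_0>0$ such that, under Assumption 1, the following holds with probability at least $1-n2^{-n}$. For all $\varepsilon\in[2^{-n/200},\varepsilon_0]$,*
$$\Big|\log T^*(\psi,\varepsilon)-\kappa\log\frac n\kappa\Big|\le C(\kappa+\log n),\qquad\kappa=\log_3\frac1\varepsilon-\frac12\log_3\log\frac1\varepsilon .$$
*The upper bound is attained by TRESS.*

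For fixed $\varepsilon$ and large $n$, this reads $T^*=n^{\kappa+O(1)}$. If $\kappa\to\infty$ and $\kappa=o(n)$, it gives $\log T^*=(1+o(1))\,\kappa\log(n/\kappa)$. In particular, no single-qubit method is polynomial in both $n$ and $1/\varepsilon$.

## 5 Conclusion

Random single-qubit Pauli measurements estimate the fidelity to a generic state at any constant accuracy with polynomially many copies. No separable strategy improves the exponent by more than an additive constant. The results are asymptotic in $n$, and we have not optimized the constants. Some exceptional targets are unavoidable for our measurement scheme, since certain states cannot be certified efficiently by nonadaptive single-qubit measurements [12].

---

# Supplementary Materials

## S1 Proofs of the Main Results

For a random scalar or matrix $G$, write $\|G\|_{L_q}=(\mathbb E\|G\|^q)^{1/q}$. We use three standard facts.

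**(F1)** If $E_i$ are independent standard exponential variables, $d$ is a real vector and $q\ge2$, then
$$\Big\|\sum_id_i(E_i-1)\Big\|_{L_q}\le C\big(\sqrt q\,\|d\|_2+q\|d\|_\infty\big).$$
This is Bernstein's inequality [20, Theorem 2.8.2] in integrated form.

**(F2)** Let a $d_1\times d_2$ complex matrix $G$ depend real-linearly on a centered Gaussian vector, and let $\sigma^2=\max\{\|\mathbb EGG^*\|,\|\mathbb EG^*G\|\}$. Then $\mathbb P[\|G\|\ge s]\le(d_1+d_2)e^{-s^2/(2\sigma^2)}$ [19, Theorem 1.5]. Consequently, $\|G\|_{L_q}\le C\sqrt q\,\sigma$ whenever $d_1,d_2\le N^2$ and $q\ge n$.

**(F3)** If $f$ is real and smooth with $|f''|\ge\tau>0$ on an interval $J$, and $\chi$ is smooth, then
$$\Big|\int_Je^{if}\chi\Big|\le C\tau^{-1/2}\Big(\sup_J|\chi|+\int_J|\chi'|\Big).$$
This is van der Corput's lemma [17, Chapter VIII, §1.2].

We also use the functions
$$t(z)=\frac{1+2z}3,\qquad B(s)=\frac{1-3s}{3-s}.$$
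They satisfy $t(z)^w=\sum_j\beta(w,j)z^j$, and $|B(s)|=1$ for $|s|=1$.

### S1.1 Technical Lemmas

Let $\mathcal D_w(H)$ be the average of $PHP$ over all Pauli strings of weight $w$. The map $\mathcal D_w$ is self-adjoint for the trace inner product.

**Lemma 1 (Flips and Pauli errors).** *(i) For every product unit vector $\phi$,*
$$\mathcal D_w(|\phi\rangle\langle\phi|)=\sum_j\frac{\beta(w,j)}{\binom nj}\sum_{|A|=j}|\phi^A\rangle\langle\phi^A| .$$
*(ii) For all weights and all states $\rho$,*
$$\mathbb E_\rho[S]=\sum_P\lambda_{|P|}\operatorname{tr}(\rho P\Psi^\circ P).$$

*Proof.* For any $2\times2$ matrix $H$,
$$XHX+YHY+ZHZ=2(\operatorname{tr}H)I-H.\tag{S1}$$
A uniformly random non-identity Pauli therefore sends $|v\rangle\langle v|$, on average, to $\frac13|v\rangle\langle v|+\frac23|v^\perp\rangle\langle v^\perp|$. Applying this on a uniformly random set of $w$ qubits proves (i).

For (ii), let $v$ range over the six Pauli eigenvectors. Then
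$$\sum_v|v\rangle\langle v|=3I,\qquad\sum_v\langle v|H|v\rangle\,|v\rangle\langle v|=H+(\operatorname{tr}H)I.$$
Using $\langle v^\perp|H|v^\perp\rangle=\operatorname{tr}H-\langle v|H|v\rangle$ and (S1), we obtain
$$\frac23\sum_v\big(\langle v|H|v\rangle+z\langle v^\perp|H|v^\perp\rangle\big)|v\rangle\langle v|=H+t(z)(XHX+YHY+ZHZ).$$
Take the $n$-th tensor power of this identity of linear maps and apply it to $\Psi^\circ$. This gives
$$3^{-n}\sum_\phi\sum_Az^{|A|}r(\phi^A)\,|\phi\rangle\langle\phi|=\sum_Pt(z)^{|P|}P\Psi^\circ P,$$
where $\phi$ ranges over the $6^n$ outcomes. Outcome $\phi$ has probability $3^{-n}\langle\phi|\rho|\phi\rangle$. Take the trace against $\rho$, multiply the coefficient of $z^j$ by $\omega_j$, and sum over $j\le k$. $\square$

**Lemma 2 (Calibration weights).** *The weights (3) satisfy $|\omega_j|\le2^{1-j}$, $\lambda_0=\omega_0=1+9^{-k}$, and $b_k\le3^{-k}\min\{1,C/\sqrt k\}$.*

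*Proof.* The first two claims follow directly from (2) and (3).

*Generating function.* The probability that the $(j+1)$-st success occurs within $m$ trials is
$$\theta_{m,j}=\sum_{i=j}^{m-1}\binom ij\Big(\frac89\Big)^{j+1}\Big(\frac19\Big)^{i-j}.$$
Hence
$$\sum_j\theta_{m,j}\Big(-\frac u2\Big)^j=\frac89\sum_{i=0}^{m-1}\Big(\frac{1-4u}9\Big)^i.$$
Set $u=2s/(3-s)$ for $|s|<3$. Then
$$\sum_{w\ge0}\beta(w,j)s^w=\Big(1+\frac u2\Big)u^j,\qquad\frac{1-4u}9=\frac{B(s)}3,\qquad\frac89\Big(1+\frac u2\Big)=1-\frac{B(s)}3 .$$
For the weights $(-1/2)^j\theta_{m,j}$, the sequence (2) therefore has generating function $1-(B/3)^m$. Combine $m=k+1$ and $m=k-1$ as in (3) to get
$$\sum_{w\ge0}\lambda_ws^w=1-\frac{B(s)^{k-1}\big(B(s)^2-1\big)}{8\cdot3^{k-1}}.\tag{S2}$$

*Coefficient bounds.* On the unit circle, the fraction in (S2) has modulus at most $\frac34\cdot3^{-k}$. Thus $|\lambda_w|\le3^{-k}$ for $w\ge1$. This also settles the second bound when $k=1$.

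Let $k\ge2$, and write $B(e^{ix})=e^{i\Theta(x)}$. Then $\Theta'(x)=4/(5-3\cos x)$, so $|\Theta''(x)|\ge\frac3{16}|\sin x|$. The function
$$\chi(x)=\frac{B(e^{ix})^2-1}8=\frac{e^{2ix}-1}{(3-e^{ix})^2}$$
satisfies $|\chi(x)|\le|\sin x|/2$ and $|\chi'(x)|\le C$. For $w\ge1$,
$$|\lambda_w|=\frac{3^{1-k}}{2\pi}\Big|\int_{-\pi}^{\pi}e^{i((k-1)\Theta(x)-wx)}\chi(x)\,dx\Big| .$$
For each $\ell\ge1$, consider the four intervals on which the distance from $x$ to $\pi\mathbb Z$ lies between $2^{-\ell-1}\pi$ and $2^{-\ell}\pi$. By (F3), they contribute at most $C(k2^{-\ell})^{-1/2}2^{-\ell}$ to the integral. Summing over $\ell$ gives $|\lambda_w|\le C3^{-k}/\sqrt k$. Since $\omega_0\ge1$, the lemma follows. $\square$

**Lemma 3 (Moment bounds).** *Let Assumption 1 hold, and let $q$ be even with $n\le q\le2n^2$.*

*(i) For every fixed Hermitian matrix $H$,*
$$\|N\operatorname{tr}(H\Psi^\circ)\|_{L_q}\le C\big(\sqrt q\,\|H\|_F+q\|H\|\big).$$

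*(ii) For every fixed real array $\gamma=(\gamma_P)$,*
$$\Big\|\sum_P\gamma_PP\Psi^\circ P\Big\|_{L_q}\le Cq\bigg(\|\gamma\|_\infty+\frac{\|\gamma\|_2}{\sqrt N}+\frac1N\Big\|\sum_P\gamma_PP\otimes P\Big\|\bigg).$$

*Proof.* We first treat Haar-random targets and then transfer the bounds.

*Scalar bound.* Write $\psi=g/\|g\|$, where $g$ is standard complex Gaussian in $\mathbb C^N$. The norm $\|g\|$ is independent of $\psi$ and $\mathbb E\|g\|^2=N$, so
$$\mathbb E[gg^*-I\mid\psi]=N\Psi^\circ.\tag{S3}$$
By Jensen's inequality, it suffices for (i) to bound $g^*Hg-\operatorname{tr}H$. Diagonalize $H$ and apply (F1).

*Decoupling.* Let $\Gamma(H)=\sum_P\gamma_PPHP$, and let $g'$ be an independent copy of $g$. The vectors $x=(g+g')/\sqrt2$ and $y=(g-g')/\sqrt2$ are independent standard complex Gaussians, and $gg^*-g'g'^*=xy^*+yx^*$. By (S3) and Jensen's inequality,
$$N\|\Gamma(\Psi^\circ)\|_{L_q}\le\|\Gamma(gg^*-g'g'^*)\|_{L_q}\le2\|\Gamma(xy^*)\|_{L_q}.$$

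*Operator bound.* Write $\Gamma(xy^*)=\sum_ix_iK_i$, where $K_i=\sum_P\gamma_PPe_iy^*P$ and $e_i$ are the standard basis vectors. Let $U=[K_1\ \cdots\ K_N]$, and let $V$ be the matrix with columns $\gamma_PPy$. Both have size $N\times N^2$. Since $\operatorname{tr}(PQ)=N\mathbf 1\{P=Q\}$ for Pauli strings $P$ and $Q$,
$$\sum_iK_iK_i^*=UU^*,\qquad\sum_iK_i^*K_i=N\sum_P\gamma_P^2Pyy^*P=NVV^*.$$
Applying (F2) conditionally on $y$ yields
$$\|\Gamma(xy^*)\|_{L_q}\le C\sqrt q\,\big(\|U\|_{L_q}+\sqrt N\,\|V\|_{L_q}\big).$$

The matrices $U$ and $V$ are real-linear in $y$, and
$$\mathbb EVV^*=\|\gamma\|_2^2I,\qquad\mathbb EV^*V=N\operatorname{diag}(\gamma_P^2),\qquad\mathbb EUU^*=N\|\gamma\|_2^2I.$$
The $(i,j)$ block of $\mathbb EU^*U$ is $\mathbb EK_i^*K_j=\sum_{P,Q}\gamma_P\gamma_Q(PQ)_{ij}\,PQ$. Therefore
$$\mathbb EU^*U=\Big(\sum_P\gamma_PP\otimes P\Big)^2 .$$
Applying (F2) to $U$ and to $V$, and dividing by $N$, proves (ii) for Haar-random targets.

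*Transfer to Assumption 1.* In each part, the random quantity is $L(\Psi^\circ)$ for a linear map $L$ whose values are Hermitian matrices of size at most $N$. Moreover, $\|L(P)\|\le N^2a$, with $a=\|H\|$ in (i) and $a=\|\gamma\|_\infty$ in (ii).

Substitute $\Psi^\circ=N^{-1}\sum_{P\ne I}\langle\psi|P|\psi\rangle P$ into $\operatorname{tr}[L(\Psi^\circ)^q]$. The result is a sum of at most $N^{2q}$ monomials $\prod_{i\le q}\langle\psi|P_i|\psi\rangle$, with coefficients of modulus at most $N(Na)^q$. By Assumption 1, the expectation of each monomial differs from its Haar value by at most $N^{-4q}$. The total difference is at most $N^{1-q}a^q\le a^q$. As $q$ is even,
$$\mathbb E\|L(\Psi^\circ)\|^q\le\mathbb E\operatorname{tr}[L(\Psi^\circ)^q]\le N\,\mathbb E_{\rm Haar}\|L(\Psi^\circ)\|^q+a^q .$$
Taking $q$-th roots and using $N^{1/q}\le2$ completes the proof. $\square$

By Markov's inequality, a random quantity exceeds four times its $L_{2n}$ norm with probability at most $16^{-n}$. Lemma 3(i) with $H=P$ and a union bound thus show that, with probability at least $1-4^{-n}$,
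$$\max_{P\ne I}|\langle\psi|P|\psi\rangle|\le C\sqrt{n/N}.\tag{S4}$$

### S1.2 Proof of Theorem 1

Let $\mathcal L=\{P:|P|\le n/50\}$. Then $|\mathcal L|\le(150e)^{n/50}\le2^{n/5}$. By Lemma 1(ii),
$$\mathbb E_\rho[S]=\sum_{w\le n/50}\lambda_w\pi_w(\rho)-\underbrace{\frac1N\sum_{P\in\mathcal L}\lambda_{|P|}}_{\rm(I)}+\underbrace{\operatorname{tr}(\rho R)}_{\rm(II)},\qquad R=\sum_{P\notin\mathcal L}\lambda_{|P|}P\Psi^\circ P .$$

*Low weights.* Since $|\lambda_w|\le2$, we have $|{\rm(I)}|\le2^{1-4n/5}$.

The Gram matrix of the vectors $P\psi$, $P\in\mathcal L$, has unit diagonal. On the event (S4), its other entries have modulus at most $C\sqrt{n/N}$. Its norm, which equals $\|\sum_{P\in\mathcal L}P\Psi P\|$, is therefore at most $1+C\sqrt n\,2^{-3n/10}$. Taking the trace against $\rho$ proves the second inequality in (i).

*High weights.* By Cauchy's formula, $\lambda_w$ is the average of $t(z)^w\sum_{j\le k}\omega_jz^{-j}$ over the circle $|z|=1/10$. On this circle,
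$$|t(z)|\le\frac25,\qquad|1-3t(z)|=\frac15,\qquad\Big|\sum_{j\le k}\omega_jz^{-j}\Big|\le3\cdot5^k\le3\cdot2^{n/80}=:\Lambda .$$
Hence $|\lambda_w|\le\Lambda(2/5)^w$. For $\gamma_P=\lambda_{|P|}\mathbf 1\{P\notin\mathcal L\}$, this gives
$$\|\gamma\|_\infty\le\Lambda(2/5)^{n/50}\le\Lambda2^{-n/40},$$
$$\frac{\|\gamma\|_2^2}N\le\frac{\Lambda^2}N\Big(1+3\cdot\frac4{25}\Big)^n=\Lambda^2\Big(\frac{37}{50}\Big)^n .$$

After reordering tensor factors,
$$\sum_Pt^{|P|}P\otimes P=\big(I+t(X\otimes X+Y\otimes Y+Z\otimes Z)\big)^{\otimes n}.$$
The two-qubit matrix on the right is normal, with eigenvalues $1+t$ and $1-3t$. On our circle, the tensor power therefore has norm at most $(7/5)^n$. Averaging over the circle and removing the terms in $\mathcal L$, we get
$$\frac1N\Big\|\sum_P\gamma_PP\otimes P\Big\|\le\Lambda\Big(\frac7{10}\Big)^n+2^{1-4n/5}.$$

Lemma 3(ii) with $q=2n$ now shows that $\|R\|\le Cn2^{-n/80}$ with probability at least $1-16^{-n}$. This bounds (II) for all $\rho$ at once. For large $n$, we have $|{\rm(I)}|+|{\rm(II)}|\le2^{-n/100}$, which proves (i).

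*Range of the score.* For a fixed outcome $\phi$, we have $S(\phi)=N\operatorname{tr}(H\Psi^\circ)$ with
$$H=\sum_{|A|\le k}\omega_{|A|}|\phi^A\rangle\langle\phi^A| .$$
The numbers $4^{-j}\binom nj$ at least double at each step up to $j=k$. Hence
$$\|H\|\le2,\qquad\|H\|_F^2\le8\cdot4^{-k}\binom nk,\qquad4^{-k}\binom nk\ge\frac n4\quad(k\ge1).$$
Lemma 3(i) with $q=2n$ and a union bound over the $6^n$ outcomes prove (ii), except with probability $(3/8)^n$.

The total failure probability is at most $4^{-n}+16^{-n}+(3/8)^n\le2^{-n}$. $\square$

### S1.3 Proof of Theorem 2

Lemma 2 gives the bound on $b_k$ and shows that Theorem 1 applies. Use $\lambda_0=\omega_0\ge1$, $\pi_0=F$ and $\pi_w\ge0$. Theorem 1(i) then gives
$$|\mathbb E_\rho\widehat F-F|\le b_k\big(1-F+2^{-n/100}\big)+2^{-n/100}\le b_k(1-F)+\alpha/2 .$$
By Theorem 1(ii), $\widehat F$ is an average of $T$ independent variables whose squares are at most $Cn4^{-k}\binom nk$. For the stated $T$, Hoeffding's inequality gives $|\widehat F-\mathbb E_\rho\widehat F|\le\alpha/2$ with probability at least $1-\delta$. $\square$

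### S1.4 Proof of Theorem 3

We construct two states with different fidelities and show that they give nearly the same weight to every product vector. Let $M=\binom nk$, so that $M\le(200e)^{n/200}\le2^{n/20}$.

*A signed distribution of error weights.* Write $B(s)^k=\sum_{w\ge0}\mu_ws^w$. The coefficients are real, and $\mu_0=3^{-k}$.

On the unit circle, $|B|=1$ and $|B'|\le2$. Parseval's identity gives $\sum_w\mu_w^2=1$ and $\sum_ww^2\mu_w^2\le4k^2$. Applying Cauchy–Schwarz separately to $w\le2k$ and $w>2k$, we obtain
$$\sum_w|\mu_w|\le\sqrt{2k+1}+\sqrt{2k}\le4\sqrt k.\tag{S5}$$

On $|s|=2$, we have $|B|\le5$. Thus $|\mu_w|\le5^k2^{-w}$, and
$$\sum_{w>n/2}|\mu_w|\le2\cdot5^k2^{-n/2}\le1/M.\tag{S6}$$

Finally, $B(t(z))=-3z/(4-z)$. The series $\sum_w\mu_wt(z)^w$ therefore vanishes to order $k$ at $z=0$, which means that
$$\sum_{w\ge0}\mu_w\beta(w,j)=0\qquad\text{for }j<k.\tag{S7}$$

*The two states.* For $w\le n/2$, put $\nu_w=\mu_w/(8\sqrt k)$, with positive and negative parts $\nu_w^\pm$. Define
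$$\sigma_\pm=\frac IN+\sum_{w\le n/2}\nu_w^\pm\,\mathcal D_w(\Psi^\circ),\qquad\rho_\pm=F_0\Psi+(1-F_0)\sigma_\pm .$$
By (S5), $\sum_w|\nu_w|\le1/2$. Hence $\sigma_\pm$ are states with $\sigma_\pm\succeq I/(2N)$, and $\rho_\pm$ are states with fidelity at least $F_0$.

The quantity $\langle\psi|\mathcal D_w(\Psi^\circ)|\psi\rangle$ equals $1-1/N$ for $w=0$. On the event (S4), it has modulus at most $Cn/N$ for $w\ge1$. For large $n$, it follows that
$$F(\rho_+)-F(\rho_-)\ge(1-F_0)\Big(\frac{3^{-k}}{8\sqrt k}-\frac{Cn}N\Big)>(1-F_0)\frac{3^{-k}}{10\sqrt k}.$$
A procedure as in the theorem thus distinguishes $\rho_+$ from $\rho_-$ with success probability at least $2/3$ under each. In particular, $T\ge1$. By decreasing $c$, we may therefore assume that $M/(n\log n)$ exceeds a sufficiently large absolute constant.

*A uniform bound over product vectors.* For a product unit vector $\phi$, let $h(\phi)=N\langle\phi|\sigma_+-\sigma_-|\phi\rangle$. By Lemma 1(i) and self-adjointness of $\mathcal D_w$, we have $h(\phi)=N\operatorname{tr}(H_\phi\Psi^\circ)$, where
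$$H_\phi=\sum_{j\le n/2}\frac{a_j}{\binom nj}\sum_{|A|=j}|\phi^A\rangle\langle\phi^A|,\qquad a_j=\sum_{w\le n/2}\nu_w\beta(w,j).$$
Here $\sum_j|a_j|\le1/2$. For $j<k$, (S6) and (S7) give $|a_j|\le1/M$. For $k\le j\le n/2$, we have $\binom nj\ge M$. Consequently,
$$\|H_\phi\|\le1/M,\qquad\|H_\phi\|_F^2\le\|H_\phi\|\,\|H_\phi\|_1\le1/M .$$

Let $\Omega$ be the supremum of $|h|$ over all product unit vectors. Take a $1/(4n)$-net of the unit sphere of $\mathbb C^2$ with at most $(9n)^4$ points, and let $\mathcal N$ consist of the $n$-fold products of its elements.

With all but one tensor factor fixed, $h$ is a Hermitian form on $\mathbb C^2$ of norm at most $\Omega$. Moving that factor to its nearest net point changes $h$ by at most $\Omega/(2n)$. Moving all $n$ factors in turn shows that $\Omega\le2\max_{\mathcal N}|h|$.

Apply Lemma 3(i) with $q$ the least even integer exceeding $5n\log_2(9n)$. The probability that $|h(\phi)|$ exceeds twice its $L_q$ norm for some $\phi\in\mathcal N$ is at most $(9n)^{4n}2^{-q}\le(9n)^{-n}$. Outside this event,
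$$\Omega\le C\bigg(\sqrt{\frac{n\log n}M}+\frac{n\log n}M\bigg)\le C\sqrt{\frac{n\log n}M}\le\frac14.\tag{S8}$$
The events (S4) and (S8) depend neither on the procedure nor on $F_0$. They hold together with probability at least $1-2^{-n}$.

*Indistinguishability.* Consider a procedure satisfying Assumption 2. Write $\Phi_o=\phi_{(1)}\otimes\cdots\otimes\phi_{(T)}$, where each $\phi_{(i)}$ is an $n$-qubit product vector depending on $o$. Under $\rho_\pm^{\otimes T}$, the outcome has a law $Q_\pm$ with density $\prod_i\langle\phi_{(i)}|\rho_\pm|\phi_{(i)}\rangle$ relative to $m$. Hence
$$\frac{dQ_+}{dQ_-}=\prod_{i=1}^T(1+\xi_i),\qquad\xi_i=\frac{\langle\phi_{(i)}|\rho_+-\rho_-|\phi_{(i)}\rangle}{\langle\phi_{(i)}|\rho_-|\phi_{(i)}\rangle}.$$
Since $\rho_-\succeq(1-F_0)I/(2N)$, we have $|\xi_i|\le2\Omega\le1/2$.

The measure $(1+\xi_i)\,dQ_-$ is the outcome law when copy $i$ is $\rho_+$ and all other copies are $\rho_-$. It has total mass one, so $\mathbb E_{Q_-}\xi_i=0$. Using $-\log(1+x)\le-x+x^2$ for $|x|\le1/2$, we obtain
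$$\mathrm{KL}(Q_-\|Q_+)=-\sum_{i=1}^T\mathbb E_{Q_-}\log(1+\xi_i)\le4T\Omega^2 .$$

Distinguishing the two states requires total variation distance at least $1/3$. By Pinsker's inequality, the divergence is then at least $2/9$. Together with (S8), this gives
$$T\ge\frac1{18\Omega^2}\ge\frac{cM}{n\log n}.\qquad\square$$

### S1.5 Proof of Corollary 1

By a union bound, Theorems 2 and 3 hold for all $1\le k\le n/200$ simultaneously with probability at least $1-n2^{-n}$.

For small $\varepsilon$, the number $\kappa$ is within absolute constant factors of $\log(1/\varepsilon)$. Hence $3^{-\kappa}/\sqrt\kappa$ is within absolute constant factors of $\varepsilon$. Choose a large absolute integer $a$, and then choose $\varepsilon_0$ so small that $\kappa\ge2(a+1)$ whenever $\varepsilon\le\varepsilon_0$.

Since $\kappa\le(n/200)\log_32$, the radii $k_\pm=\lfloor\kappa\rfloor\pm a$ lie in $[1,n/200]$ for large $n$. They also lie in $[\kappa/2,2\kappa]$, so the choice of $a$ ensures that
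$$b_{k_+}\le\frac\varepsilon2,\qquad\varepsilon\le\frac{3^{-k_-}}{20\sqrt{k_-}} .$$
Theorem 2 with $\alpha=\varepsilon/2$ and $\delta=1/3$, and Theorem 3 with $F_0=0$, give
$$\frac c{n\log n}\binom n{k_-}\le T^*(\psi,\varepsilon)\le\frac{Cn}{\varepsilon^2}\binom n{k_+}.$$
Finally, $(n/k)^k\le\binom nk\le(en/k)^k$ implies
$$\log\binom n{k_\pm}=\kappa\log\frac n\kappa+O(\kappa+\log n).$$
Taking logarithms in the bounds on $T^*$ completes the proof. $\square$
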